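\documentclass[oneside,reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Ho}{{\rm H}}
\newcommand{\rH}{\widetilde{\rm H}}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\chr}{char}

\title[Rational and integral dimension of hyperbolic groups]{Hyperbolic groups of rational dimension three and integral dimension five}
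\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a torsion-free hyperbolic group whose cohomological dimension is $3$ over $\bQ$ and $5$ over $\bZ$. This answers the question whether the ratio of the two dimensions can be smaller than $2/3$. More generally, every pair of integers $1\leq d\leq D\leq 5d/3$ occurs. The proof glues cells whose boundaries are acyclic in high degrees up to $2$-torsion. Along the way we find a simplicial complex with Leray number $3$ over $\bQ$ and $5$ over $\bF_2$. We also show that the Leray numbers of any finite complex, over all fields at once, are the cohomological dimensions of a hyperbolic group.
\end{abstract}

\maketitle

\section{Introduction}

The cohomological dimension $\cd_R G$ of a group depends on the coefficient ring $R$. For groups with torsion this is evident, since a nontrivial finite group has dimension $0$ over $\bQ$ and infinite dimension over $\bZ$. For fundamental groups of finite aspherical complexes it is much harder to make the two dimensions differ. If $G$ is also hyperbolic, then $\cd_R G-1$ is the cohomological dimension over $R$ of the boundary $\partial G$, by a theorem of Bestvina and Mess~\cite{BM}. The possible discrepancy therefore bears on which compact spaces are boundaries of groups.

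The basic examples also go back to~\cite{BM}. They are finite index subgroups of Coxeter groups, with $\cd_\bQ G=2$ and $\cd_\bZ G=3$. Further examples were given by Dicks and Leary~\cite{DL} and by Dranishnikov~\cite{Dra}, whose groups are hyperbolic with Pontryagin surfaces as boundaries. Direct powers have dimensions $2k$ and $3k$, but they are no longer hyperbolic and the ratio stays the same. This leads to three questions:
\begin{itemize}
\item Is there a torsion-free hyperbolic group $G$ with $\cd_\bQ G/\cd_\bZ G<2/3$?
\item The virtual cohomological dimension of a right-angled Coxeter group is the Leray number of its defining flag complex, see~\cite{Bes,CKV}. How strongly can a Leray number depend on the field?
\item Can the Leray numbers of an arbitrary complex, flag or not, be realized by a hyperbolic group?
\end{itemize}

The first question is recorded in Kapovich's problem list~\cite{Kap}. We know of no earlier group with a finite classifying space, hyperbolic or not, whose ratio is below $2/3$. We show that the answer is yes. By Theorem~\ref{thm:main}, for all integers $1\leq d\leq D\leq 5d/3$ there is a torsion-free hyperbolic group $G$ with
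\[
\cd_\bQ G=d\qquad\text{and}\qquad \cd_\bZ G=D\ .
\]
In particular the ratio $3/5$ is attained, and the difference of the two dimensions is unbounded among hyperbolic groups. We do not decide whether the ratio can be arbitrarily small.

Our point of view has a parallel in the work of Torras and Pennig~\cite{TP} on persistent homology. There, a space is presented as the realization of a diagram, the pieces are controlled up to a small error, and carriers and the Mayer-Vietoris spectral sequence pass this control to the whole space. Their error is a shift of the persistence parameter. Ours is multiplication by a power of $2$, which is invisible over $\bQ$ and may hide anything over $\bF_2$. The resulting gluing statement, Lemma~\ref{lem:gluing}, is elementary. The difficulty lies in finding pieces to which it applies.

These pieces come from our treatment of the second question. In Section~\ref{sec:base} we study a non-orientable three-dimensional complex $L$ with cyclically ordered vertices. Its induced subcomplexes have no homology above degree one as soon as they miss four consecutive vertices. In Section~\ref{sec:raising} we glue finitely many cones on $L$ by reflections, following the pattern of a binary linear code. This raises the top degree of the mod $2$ homology by one. The rational homology is a sum indexed by the codewords, and we choose the code so that every word has four consecutive zeros. The outcome is a complex with Leray number $3$ over $\bQ$ and $5$ over $\bF_2$, see Theorem~\ref{thm:leray}.

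This complex is not flag, so it does not define a right-angled Coxeter group. In Section~\ref{sec:groups} we remove this obstacle by answering the third question affirmatively (Theorem~\ref{thm:realization}). Since Leray numbers add under joins, this also provides a hyperbolic substitute for direct products.

Several ingredients are borrowed. The complex $L$ is modelled on the neighbourly triangulations of the three-dimensional Klein bottle due to K\"uhnel and Lassmann~\cite{KL}. The splitting of homology over codewords is the formula of Suciu and Trevisan~\cite{ST} and of Choi and Park~\cite{CP}. Replacing cubes by simplices is Osajda's thickening~\cite{Osa}, which was used in~\cite{CKV} to raise Leray numbers. The new point here is to raise the Leray number in one characteristic while keeping it fixed in the others. Section~\ref{sec:groups} rests on the pseudomanifolds of Januszkiewicz and \'Swi\k{a}tkowski~\cite{JS}, and its dimension count follows the pattern of Bestvina's~\cite{Bes}, extended to complexes of groups in~\cite{PP}. Apart from standard algebraic topology, the proofs use only the results quoted in Section~\ref{sec:background}.

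\section{Background}\label{sec:background}

\subsection{Posets, carriers and nerves}
All simplicial complexes are finite and contain the empty face. For a complex $K$ with vertex set $V$, we write $K[S]$ for the subcomplex induced on $S\subseteq V$ and $\lk_K\sigma$ for the link of $\sigma$, so that $\lk_K\emptyset=K$. The empty space has reduced homology of rank one, in degree $-1$. The letter $\bF$ always denotes a field.

We identify a poset with its order complex. We need two standard consequences of the carrier lemma, see~\cite[Sec.~10]{Bjo}.
\begin{itemize}
\item {\bf closure:} if $f:P\to P$ preserves order and $f(x)\geq x$ for all $x$, or $f(x)\leq x$ for all $x$, then $P\simeq f(P)$.
\item {\bf nerve:} if a complex is covered by subcomplexes all of whose nonempty intersections are contractible, then it is homotopy equivalent to the nerve of the cover.
\end{itemize}

\subsection{Leray numbers}
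\begin{defn}
The \emph{Leray number} $\ell_\bF(K)$ is the least $d\geq0$ such that $\rH_i(\lk_K\sigma;\bF)=0$ for all $i\geq d$ and all $\sigma\in K$, including $\sigma=\emptyset$.
\end{defn}

Equivalently, $\ell_\bF(K)$ is the least $d\geq 0$ such that $\rH_i(K[S];\bF)=0$ for all $i\geq d$ and all $S\subseteq V$, see~\cite[Prop.~3.1]{KM}. Links in a join are joins of links, so the K\"unneth formula gives
\begin{equation}\label{eq:join}
\ell_\bF(K*K')=\ell_\bF(K)+\ell_\bF(K')\ .
\end{equation}

\begin{exmp}\label{ex:small}
The complex $S^0$ consisting of two points has Leray number $1$ over every field. A triangulated projective plane has Leray number $3$ in characteristic two and $2$ in every other characteristic.
\end{exmp}

\subsection{Large complexes and hyperbolic groups}
A simplicial complex is \emph{$7$-large} if it is flag and its $1$-skeleton has no induced cycle of length $4$, $5$ or $6$.

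\begin{thm}[Januszkiewicz and \'Swi\k{a}tkowski]\label{thm:JS}\leavevmode
\begin{enumerate}[(a)]
\item A finite connected $7$-large complex is aspherical, and its fundamental group is hyperbolic.
\item Let $V$ be a set with $m+1\geq2$ elements. There is a finite, pure $m$-dimensional, $7$-large complex $Y$ with the following properties. Each $(m-1)$-simplex lies in exactly two $m$-simplices, $Y$ is orientable, and there is a colouring $\pi$ of the vertices of $Y$ by $V$ which is injective on every simplex.
\end{enumerate}
\end{thm}

Part (a) is~\cite[Thms.~2.1 and~4.1]{JS}. For (b) see~\cite[Cor.~19.2]{JS} and its proof, or the construction in~\cite[Sec.~3]{ABJ}. These pseudomanifolds are developments of simplices of groups, and $\pi$ is the projection to the simplex. If we order the vertices of each $m$-simplex $c$ by colour, then an orientation amounts to signs $\veps(c)=\pm1$ which are opposite on any two $m$-simplices sharing an $(m-1)$-face.

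Recall that $\cd_R G$ is the supremum of all $i$ such that $\Ho^i(G;M)\neq0$ for some $RG$-module $M$. If $G$ is the fundamental group of a finite aspherical complex, then $G$ is torsion-free, and $\Ho^i(G;M)$ is the cohomology of this complex with local coefficients. For a torsion-free hyperbolic group we have, by~\cite[Cor.~1.4]{BM},
\begin{equation}\label{eq:BM}
\dim\partial G=\cd_\bZ G-1\qquad\text{and}\qquad\dim_\bQ\partial G=\cd_\bQ G-1\ .
\end{equation}

\section{Gluing up to torsion}\label{sec:gluing}

A finite poset $P$ is assembled from the cones $P_{\leq x}$, each attached along its boundary $P_{<x}$. The next lemma says that errors in the acyclicity of these boundaries accumulate at most once per layer, whatever the local coefficients are.

\begin{lem}\label{lem:gluing}
Let $P$ be a finite poset whose order complex has dimension $h$, and let $\cM$ be a local system of abelian groups on $P$. Let $i\geq0$ and $e\geq1$ be integers. If $e$ annihilates $\rH^{i-1}(P_{<x};\cM_x)$ for all $x\in P$, then $e^{h+1}$ annihilates $\Ho^i(P;\cM)$.
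\end{lem}
\begin{proof}
Let the height of $x$ be the dimension of $P_{\leq x}$, and let $F^pP$ consist of the elements of height at most $p$. A chain in $F^pP$ that is not in $F^{p-1}P$ has exactly one element of height $p$, namely its largest. Also, $\cM$ is constant on each cone $P_{\leq x}$. The spectral sequence of the filtration therefore reads
\[
E_1^{p,i-p}=\bigoplus_{x\text{ of height }p}\rH^{i-1}(P_{<x};\cM_x)\ \Rightarrow\ \Ho^i(P;\cM)\ .
\]
So $\Ho^i(P;\cM)$ has a filtration with $h+1$ quotients, each annihilated by $e$.
\end{proof}

Both of our constructions glue copies of a single cone, which we now describe.

\begin{defn}
The \emph{chamber} $\cC(K)$ of a complex $K$ is the poset of all its faces, including $\emptyset$. For a set $S$ of vertices, $\cC^S(K)$ is the subposet of faces that meet $S$.
\end{defn}

Notice that a chain $\sigma_0\subset\dots\subset\sigma_j$ lies in $\cC^S(K)$ exactly when $\sigma_0$ meets $S$.

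\begin{lem}\label{lem:chamber}
For all $i$ we have $\Ho_i(\cC(K),\cC^S(K);\bF)\cong\rH_{i-1}(K[S];\bF)$.
\end{lem}
\begin{proof}
The poset $\cC(K)$ is a cone. The map $\sigma\mapsto\sigma\cap S$ shows that $\cC^S(K)$ is homotopy equivalent to the poset of nonempty faces of $K[S]$.
\end{proof}

\section{A non-orientable complex on a cycle}\label{sec:base}

Put $n=2^{13}$. The precise value matters only in Lemma~\ref{lem:code}.

\begin{defn}
Let $L$ be the complex on $\bZ/n$ generated by the oriented tetrahedra
\begin{align*}
\alpha_x&=[x,x+1,x+3,x+5]\ , & \beta_x&=[x,x+2,x+3,x+5]\ ,\\
\gamma_x&=[x,x+2,x+4,x+5]\ , & \delta_{x,y}&=[x,x+1,y,y+1]\ ,
\end{align*}
where $x,y\in\bZ/n$ and $y-x\in\{5,\dots,n-5\}$.
\end{defn}

Since $\delta_{x,y}=\delta_{y,x}$, there are $3n+n(n-9)/2=n(n-3)/2$ tetrahedra. The following table lists the triangles of $L$ up to translation, with all the tetrahedra containing them.
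\begin{equation}\label{eq:table}
\begin{array}{l|l@{\qquad\quad}l|l}
\{0,1,3\} & \alpha_0,\ \beta_{-2} & \{0,3,5\} & \alpha_0,\ \beta_0\\
\{0,2,3\} & \beta_0,\ \gamma_{-2} & \{0,1,5\} & \alpha_0,\ \delta_{0,5}\\
\{0,2,4\} & \gamma_0,\ \alpha_{-1} & \{0,1,j\},\ 6\leq j\leq n-5 & \delta_{0,j-1},\ \delta_{0,j}\\
\{0,2,5\} & \beta_0,\ \gamma_0 & \{0,1,n-4\} & \delta_{0,n-5},\ \gamma_{-4}
\end{array}
\end{equation}
In particular, every triangle lies in exactly two tetrahedra, and every pair of vertices is an edge.

\begin{lem}\label{lem:nonorientable}
If $\chr\bF\neq2$, then $\Ho_3(L;\bF)=0$. For every field, $\Ho_2(\lk_L\{0\};\bF)\neq0$.
\end{lem}
\begin{proof}
Take a $3$-cycle, and let $a_x,b_x,c_x$ be its coefficients on $\alpha_x,\beta_x,\gamma_x$. The translates by $x$ of the triangles $\{0,3,5\}$, $\{0,2,5\}$, $\{0,2,4\}$ and $\{0,1,3\}$ give, in this order,
\[
a_x+b_x=0\ ,\qquad b_x+c_x=0\ ,\qquad a_{x-1}=c_x\ ,\qquad b_{x-2}=a_x\ .
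\]
By the first three equations, $a_x=c_x=-b_x$ is independent of $x$. The fourth then gives $2a_x=0$, so all these coefficients vanish. Using the triangles $\{x,x+1,x+j\}$ for $j=5,6,\dots,n-5$ in turn, we see that the coefficient of every $\delta_{x,x+j}$ vanishes too.

The link of $0$ has $n-1$ vertices. By symmetry it has $2(n-3)$ triangles, and hence $3(n-3)$ edges, so its Euler characteristic is $2$. By~\eqref{eq:table} it contains the edges $\{1,j\}$ for $5\leq j\leq n-4$, as well as $\{1,3\}$, $\{2,3\}$, $\{2,4\}$, $\{-1,2\}$, $\{-2,1\}$ and $\{-3,2\}$. Thus it is connected, and its second Betti number is positive.
\end{proof}

The key property of $L$ is that most of its induced subcomplexes have no homology in degree two.

\begin{prop}\label{prop:gap}
Suppose that $S\subseteq\bZ/n$ misses four consecutive elements. Then $\rH_i(L[S];\bF)=0$ for all $i\geq2$.
\end{prop}
\begin{proof}
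We will use twice the following consequence of the Mayer-Vietoris sequence. If $\rH_i=0$ for all $i\geq k$ in a complex, then the same holds after attaching a cone along a subcomplex that has $\rH_i=0$ for all $i\geq k-1$.

After a translation, $S$ is contained in the interval of integers $I=\{0,\dots,n-5\}$. Describe a subset of $I$ by the sequence of gaps between its consecutive elements. The remaining cyclic gap, from the largest element to the smallest, is at least $5$. It follows from the definition and from~\eqref{eq:table} that the faces of $L[I]$ of dimensions $3$ and $2$ have the gap sequences
\begin{align*}
&(1,2,2),\ (2,1,2),\ (2,2,1),\ (1,g,1)\ ,\\
&(1,2),\ (2,1),\ (2,2),\ (2,3),\ (3,2),\ (1,g),\ (g,1)\ ,
\end{align*}
where $g\geq4$. Build $L[S]$ by adding its vertices in increasing order. When $v$ is added, label each earlier vertex $u$ by $v-u$. The link of $v$ at that moment is an induced subcomplex of the complex $B$ on the positive integers with triangles and edges
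\begin{align*}
&\{2,4,5\},\ \{2,3,5\},\ \{1,3,5\},\ \{1,g+1,g+2\}\ ,\\
&\{2,3\},\ \{1,3\},\ \{2,4\},\ \{3,5\},\ \{2,5\},\ \{g,g+1\},\ \{1,g+1\}\ ,
\end{align*}
where again $g\geq4$.

Now order the vertices of $B$ as $4,2,5,3,1,6,7,\dots$. Their links among the preceding vertices are the full simplices on
\[
\emptyset,\quad\{4\},\quad\{2,4\},\quad\{2,5\},\quad\{3,5\},\quad\{1,5\},\quad\{1,6\},\quad\dots
\]
Hence a finite induced subcomplex of $B$ is built by attaching cones along simplices, possibly empty. It therefore has $\rH_i=0$ for $i\geq1$. Consequently $L[S]$ has $\rH_i=0$ for $i\geq2$.
\end{proof}

\section{Raising the Leray number in characteristic two}\label{sec:raising}

We now choose the pattern in which copies of $\cC(L)$ are glued. It must be generic enough for the cells to meet properly, and small enough for Proposition~\ref{prop:gap} to control all of the rational homology. Let $A=\bF_2^{106}$.

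\begin{lem}\label{lem:code}
There is a map $\lambda:\bZ/n\to A$ such that
\begin{enumerate}[(i)]
\item the values of $\lambda$ at any eight distinct points are linearly independent,
\item for every linear form $\xi:A\to\bF_2$, the set $S_\xi=\{v\mid\xi(\lambda(v))=1\}$ misses four consecutive elements.
\end{enumerate}
\end{lem}
\begin{proof}
Choose the values independently and uniformly. There are at most $n^8=2^{104}$ nonempty sets of at most eight points, and $\lambda$ sums to zero on each with probability $2^{-106}$. So (i) fails with probability at most $1/4$.

Condition (ii) is trivial for $\xi=0$. Split $\bZ/n$ into $2048$ blocks of four consecutive elements. For $\xi\neq0$, the set $S_\xi$ meets all blocks with probability $(15/16)^{2048}\leq\exp(-128)<2^{-128}$. So (ii) fails with probability less than $2^{-22}$.
\end{proof}

Fix such a map. For $\sigma\in L$, let $A_\sigma\subseteq A$ be the span of $\lambda(\sigma)$. Two faces of $L$ have at most eight vertices in total, so (i) gives
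\begin{equation}\label{eq:lattice}
A_\sigma\cap A_\tau=A_{\sigma\cap\tau}\ ,\qquad\text{and}\qquad A_\sigma\subseteq A_\tau\iff\sigma\subseteq\tau\ .
\end{equation}

\begin{defn}
A \emph{cube of type $\sigma\in L$} is a coset of $A_\sigma$ in $A$. We denote by $\cQ$ the poset of all cubes, ordered by inclusion. We denote by $T$ the simplicial complex on $A$ whose faces are the subsets of cubes.
\end{defn}

By~\eqref{eq:lattice} the type of a cube is well defined, and a nonempty intersection of cubes is a cube. The cubes contained in a cube of type $\sigma$ form the poset of nonempty faces of $[0,1]^\sigma$. Hence $\cQ$ is the face poset of a four-dimensional regular CW-complex.

\begin{prop}\label{prop:cubical}
We have $\Ho_4(\cQ;\bF_2)\neq0$. If $\chr\bF\neq2$, then $\Ho_i(\cQ;\bF)=0$ for all $i\geq3$.
\end{prop}
\begin{proof}
By~\eqref{eq:table}, each $3$-cube lies in exactly two $4$-cubes. The sum of all $4$-cubes is thus a nonzero cellular cycle over $\bF_2$ in the top dimension.

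Suppose that $\chr\bF\neq2$. A chain of cubes is determined by its types and its smallest member. The simplicial chain groups of $\cQ$ are therefore
\[
C_j(\cQ;\bF)=\bigoplus_{\sigma_0\subset\dots\subset\sigma_j\text{ in }\cC(L)}\bF[A/A_{\sigma_0}]\ ,
\]
and the face maps are induced by the projections between quotients of $A$. The group $A$ acts by translations. As $2$ is invertible, the chain complex splits into eigenspaces for the characters $(-1)^\xi$, where $\xi$ runs over the linear forms on $A$.

The $\xi$-eigenspace of $\bF[A/A_\sigma]$ is spanned by the image of $\sum_{a\in A}(-1)^{\xi(a)}[a]$. This image is nonzero exactly when $\xi$ vanishes on $A_\sigma$, that is, when $\sigma\cap S_\xi=\emptyset$. These images are compatible with the projections. So the $\xi$-eigenspace of $C_*(\cQ;\bF)$ is the chain complex of the pair $(\cC(L),\cC^{S_\xi}(L))$, and Lemma~\ref{lem:chamber} gives
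\[
\Ho_i(\cQ;\bF)\cong\bigoplus_\xi\rH_{i-1}(L[S_\xi];\bF)\ .
\]
For $i\geq3$ every summand vanishes, by Lemma~\ref{lem:code}(ii) and Proposition~\ref{prop:gap}.
\end{proof}

\begin{thm}\label{thm:leray}
We have $\ell_\bF(T)=5$ if $\chr\bF=2$, and $\ell_\bF(T)=3$ otherwise.
\end{thm}
\begin{proof}
For a nonempty face $\rho\in T$, let $\overline\rho$ be the smallest cube containing it. The map $\rho\mapsto\overline\rho$ preserves order and satisfies $\overline\rho\supseteq\rho$. Hence $\lk_T\emptyset=T\simeq\cQ$.

Let $\rho\neq\emptyset$. If $\rho\neq\overline\rho$, then $\lk_T\rho$ is a cone, with any element of $\overline\rho\setminus\rho$ as apex. Otherwise $\rho$ is a cube, say of type $\sigma$. Applying the same map to the faces strictly containing $\rho$ gives $\lk_T\rho\simeq\cQ_{>\rho}$. By~\eqref{eq:lattice}, this poset is isomorphic to $\{\tau\in L\mid\tau\supsetneq\sigma\}$, so $\lk_T\rho\simeq\lk_L\sigma$.

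Up to homotopy, and leaving out cones, the links of $T$ are thus $\cQ$, $L$ and the links of nonempty faces of $L$. The last have dimension at most two. In characteristic two, the top degree in which homology occurs is $4$, by Proposition~\ref{prop:cubical}. In any other characteristic it is $2$, by Proposition~\ref{prop:cubical} and Lemma~\ref{lem:nonorientable}.
\end{proof}

\begin{rem}
By Hochster's formula, $\ell_\bF(K)$ is the Castelnuovo-Mumford regularity of the Stanley-Reisner ring $\bF[K]$, see~\cite{KM}. So the $k$-fold join of $T$ gives a ring of regularity $3k$ over $\bQ$ and $5k$ over $\bF_2$.
\end{rem}

\section{Hyperbolic groups from simplicial complexes}\label{sec:groups}

\subsection{Realizing Leray numbers}
Let $K$ be a complex with vertex set $V$, and assume that $K$ is not a simplex. Take $Y$, $\pi$ and $\veps$ for the set $V$ as in Theorem~\ref{thm:JS}(b). For a face $y\in Y$, let $\kappa(y)=V\setminus\pi(y)$ be the set of colours missing from $y$. We consider the poset
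\[
P=\{y\in Y\mid\kappa(y)\in K\}\ ,
\]
ordered by inclusion. It is closed under passing to larger faces of $Y$. It contains all facets of $Y$, and it does not contain $\emptyset$. For $y\in P$, the map $\kappa$ is an order-reversing bijection from $P_{\leq y}$ to the faces of $K$ containing $\kappa(y)$. In particular
\begin{equation}\label{eq:boundaries}
P_{<y}\simeq\lk_K\kappa(y)\ ,
\end{equation}
and for a facet $c$ the order complex of $P_{\leq c}$ is a copy of the chamber $\cC(K)$.

The main step in the next proof is Haglund's observation that face complexes inherit largeness, see~\cite{JS2}. We include the argument for completeness.

\begin{lem}\label{lem:large}
$P$ is homotopy equivalent to a finite $7$-large complex.
\end{lem}
\begin{proof}
Let $N$ be the complex whose vertices are the nonempty faces of $Y$, and in which a set of faces spans a simplex when its union is a face of $Y$. Cover $P$ by the cones $P_{\geq y}$ for $y\in P$. The intersection of $P_{\geq y_0},\dots,P_{\geq y_j}$ is the cone $P_{\geq y_0\cup\dots\cup y_j}$ if this union is a face, and is empty otherwise. By the nerve theorem $P\simeq N[P]$. Induced subcomplexes of $7$-large complexes are $7$-large, so it is enough to treat $N$.

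The complex $N$ is flag because $Y$ is. Suppose that it has an induced cycle $y_1,\dots,y_r$ with $4\leq r\leq6$. Among all such cycles, choose one with the fewest members that are not single vertices of $Y$. As $Y$ is $7$-large there is such a member, say $y_1$. Since $y_1\cup y_3\notin Y$ and $Y$ is flag, some $v\in y_1$ satisfies $\{v\}\cup y_3\notin Y$. This shows that $\{v\}\neq y_2,y_3$. Also $\{v\}\neq y_j$ for $j\geq4$, because $\{v\}\cup y_2\in Y$ while $y_j\cup y_2\notin Y$.

Now $\{v\}$ is adjacent to $y_2$ and $y_r$, but not to $y_3$. Let $j\geq4$ be the least index such that $\{v\}$ is adjacent to $y_j$. Then $\{v\},y_2,\dots,y_j$ is an induced cycle of length between $4$ and $6$, which contradicts our choice.
\end{proof}

\begin{lem}\label{lem:cycle}
Let $P_0$ be a component of $P$ and let $d=\ell_\bF(K)$. Then $\Ho_d(P_0;\bF)\neq0$.
\end{lem}
\begin{proof}
Choose $S\subseteq V$ with $\rH_{d-1}(K[S];\bF)\neq0$, and write $\cC=\cC(K)$ and $\cC^S=\cC^S(K)$. By Lemma~\ref{lem:chamber} there is a $d$-chain $z$ of $\cC$ representing a nonzero class in $\Ho_d(\cC,\cC^S;\bF)$. For a simplicial chain $w$ of $\cC$ and a facet $c$ of $Y$, let $w_c$ be the copy of $w$ in $P_{\leq c}$.

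Fix a facet $c_0\in P_0$. Split it as $c_0=u\sqcup u'$, where $\pi(u)=S$. Summing over the facets of $Y$ that contain $u'$, put
\[
\zeta=\sum_{c\supseteq u'}\veps(c)\,z_c\ .
\]
We claim that $\zeta$ is a cycle. Let $\theta=(\sigma_0\subset\dots\subset\sigma_{d-1})$ be a simplex of $\cC^S$, and pick $v\in\sigma_0\cap S$. For a facet $c$, let $c^v$ be the other facet containing all vertices of $c$ whose colour is not $v$. The involution $c\mapsto c^v$ preserves the set of facets containing $u'$ and reverses $\veps$. Moreover $\theta_c=\theta_{c^v}$, since $v$ belongs to every $\sigma_i$. Hence $\sum_{c\supseteq u'}\veps(c)\theta_c=0$. As $\partial z$ is a combination of such simplices $\theta$, the claim follows.

To detect $\zeta$, define $r:C_*(P;\bF)\to C_*(\cC,\cC^S;\bF)$ as follows. A simplex $y_0\subset\dots\subset y_j$ is sent to its image under $\kappa$ if $y_j\supseteq u$, and to zero otherwise. To see that $r$ is a chain map, the only case to check is the deletion of $y_j$ when $y_j\supseteq u$ and $y_{j-1}\not\supseteq u$. In that case $\kappa(y_{j-1})$ meets $S$, so $\kappa$ sends the resulting face into $\cC^S$, as required.

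The only facet containing both $u$ and $u'$ is $c_0$. Thus $r(\zeta)=\veps(c_0)z$, which is not a boundary. Finally, $r$ vanishes on the components other than $P_0$ that meet $\zeta$ in the following sense: the summands $z_c$ lying in them have $c\neq c_0$, so $r(z_c)=0$. The part of $\zeta$ in $P_0$ is therefore a cycle with the same image under $r$.
\end{proof}

\begin{thm}\label{thm:realization}
Let $K$ be a finite simplicial complex which is not a simplex. There is a torsion-free hyperbolic group $G$ such that
\[
\cd_\bF G=\ell_\bF(K)\ \text{ for every field }\bF\ ,\qquad\text{and}\qquad\cd_\bZ G=\max_\bF\ell_\bF(K)\ .
\]
\end{thm}
\begin{proof}
Let $P_0$ be a component of $P$ and let $G=\pi_1(P_0)$. By Lemma~\ref{lem:large} and Theorem~\ref{thm:JS}(a), the space $P_0$ is aspherical and $G$ is torsion-free and hyperbolic.

Let $M$ be an $\bF G$-module and let $i>\ell_\bF(K)$. By~\eqref{eq:boundaries} we have $\rH^{i-1}(P_{<y};M)=0$ for all $y\in P_0$, where the coefficients are constant. Lemma~\ref{lem:gluing} with $e=1$ gives $\Ho^i(G;M)=0$. Hence $\cd_\bF G\leq\ell_\bF(K)$, and equality follows from Lemma~\ref{lem:cycle}.

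Put $D=\max_\bF\ell_\bF(K)$. An $\bF G$-module is also a $\bZ G$-module, so $\cd_\bZ G\geq D$. On the other hand, each link in $K$ has no reduced homology in degrees $\geq D$ over any field. By the universal coefficient theorem, its reduced integral homology vanishes in these degrees and is free in degree $D-1$. Its reduced cohomology in degrees $\geq D$ then vanishes with coefficients in any abelian group. Lemma~\ref{lem:gluing} now gives $\cd_\bZ G\leq D$.
\end{proof}

\subsection{Rational and integral dimension}
It remains to apply Theorem~\ref{thm:realization} to suitable joins.

\begin{thm}\label{thm:main}
Let $d$ and $D$ be integers with $1\leq d\leq D\leq5d/3$. There is a torsion-free hyperbolic group $G$ such that
\[
\cd_\bZ G=\cd_{\bF_2}G=D\ ,\qquad\text{and}\qquad\cd_\bF G=d\ \text{ whenever }\chr\bF\neq2\ .
\]
In particular, there is one with $\cd_\bQ G=3$ and $\cd_\bZ G=5$.
\end{thm}
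\begin{proof}
Write $D-d=2a+b$ with $a\geq0$ and $b\in\{0,1\}$. The hypothesis says that $3a+3b/2\leq d$. As $d$ is an integer, this implies $3a+2b\leq d$. Let $K$ be the join of $a$ copies of $T$, of $b$ copies of a triangulated projective plane, and of $d-3a-2b$ copies of $S^0$. By~\eqref{eq:join}, Example~\ref{ex:small} and Theorem~\ref{thm:leray}, its Leray number is $d+2a+b=D$ in characteristic two and $d$ otherwise. Since $d\geq1$, it is not a simplex, and Theorem~\ref{thm:realization} applies.
\end{proof}

\begin{cor}
For every $k\geq1$ there is a torsion-free hyperbolic group whose boundary has covering dimension $5k-1$ and rational cohomological dimension $3k-1$.
\end{cor}
\begin{proof}
Take $d=3k$ and $D=5k$, and use~\eqref{eq:BM}.
\end{proof}

\begin{rem}
The excess cohomology of these groups has bounded exponent. Indeed, for each link of $K$, the reduced integral homology in degrees $\geq d$ and the torsion in degree $d-1$ are finite $2$-groups. By the universal coefficient theorem and Lemma~\ref{lem:gluing}, a single power of $2$ annihilates $\Ho^i(G;M)$ for all $i>d$ and all $\bZ G$-modules $M$.
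\end{rem}

\section{Conclusion}
The ratio of the rational to the integral cohomological dimension of a torsion-free hyperbolic group can be as small as $3/5$, and so it is not bounded below by $2/3$. The gain comes from one gluing step, governed by a linear code, which raises a Leray number over $\bF_2$ and leaves it unchanged over $\bQ$. The infimum of the ratio remains unknown. So does the existence of a bound for $\cd_\bZ G$ in terms of $\cd_\bQ G$ for such groups. By Theorem~\ref{thm:realization}, any finite complex whose Leray numbers over $\bQ$ and over some $\bF_p$ have a smaller ratio would at once give a hyperbolic group with that ratio or less.

\end{document}
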